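\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ku}{\Bbbk}
\newcommand{\g}{\mathfrak g}
\newcommand{\ug}{\mathfrak u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\ot}{\otimes}
\newcommand{\pa}{\partial}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Vect}{\operatorname{Vec}}

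\begin{document}

\title[Quantization of restricted simple Lie algebras]
{On the quantization of restricted simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The characteristic is $p>3$. We classify the restricted simple Lie algebras whose category of restricted modules deforms to a braided tensor category that is not symmetric. No classical Lie algebra has this property. Those that have it are the special algebra $S(3)$, the Hamiltonian algebras $H(2n)$, the contact algebras $K(2n+1)$ with $n\equiv-3 \bmod p$, and the Melikyan algebra. Each of them gives rise to a factorizable ribbon quasi-Hopf algebra of dimension $p^{\dim\g}$ whose category of modules has no non-trivial tensor subcategory. The construction replaces the Drinfeld associator, which is not available in positive characteristic, by an estimate on weights and an invariance argument.
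\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

By a theorem of Drinfeld \cite{D}, in characteristic $0$ every Lie algebra with an invariant symmetric tensor $\Omega$ can be quantized. The $R$-matrix $\exp(\hbar\Omega/2)$ and the associator have all primes in their denominators, so the construction does not reduce modulo $p$.

Let $\ku$ be an algebraically closed field of characteristic $p>3$. A model for a quantization over $\ku$ is the Drinfeld double of the bosonized restricted Jordan plane of \cite{CLW}. Andruskiewitsch and Pe\~na Pollastri \cite{AP} presented this double and proved that it is an extension of $\ug(\mathfrak{sl}_2)$ by a local commutative Hopf algebra. One reads from their presentation that it is a filtered deformation of the restricted enveloping algebra of $\mathfrak{sl}_2\ltimes\mathfrak{sl}_2^*$, a Lie algebra with an invariant form. Similar extensions appear in \cite{AN,A+}. They reflect the presence of a large abelian ideal, which allows one to construct the quantum object from finite group schemes.

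We consider here the opposite case, where the Lie algebra is simple. A \emph{quantization} of a finite-dimensional restricted Lie algebra $\g$ is a quasitriangular quasi-Hopf algebra $(\cD,\Phi,R)$ over $\ku[[\hbar]]$, free as a module, such that
\begin{align*}
(\cD,\Phi,R)&\equiv(\ug(\g),1,1)\mod\hbar, & R_{21}R&\neq1.
\end{align*}
The multiplication and the comultiplication may both be deformed. The last condition excludes the twists of $\ug(\g)$, which do not change the tensor category. Our results are the following.

\begin{enumerate}[leftmargin=*]
\item A restricted simple Lie algebra has a quantization if and only if it is one of
\begin{align*}
&S(3), & &H(2n), & &K(2n+1)\ \text{ with } n\equiv-3\bmod p, & &M\ \ (p=5),
\end{align*}
where $M$ is the Melikyan algebra. Equivalently, it has an invariant form and is \emph{not} classical. See Theorems \ref{thm:existence} and \ref{thm:classification}.

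\medbreak
\item For these algebras the quantization can be chosen polynomial in $\hbar$. At $\hbar=1$ we get a factorizable ribbon quasi-Hopf algebra $\ug_\Omega(\g)$, of dimension
\begin{align*}
&p^{2(p^3-1)}, & &p^{p^{2n}-2}, & &p^{p^{2n+1}}, & &5^{125}
\end{align*}
respectively. Its modules form a modular tensor category without non-trivial tensor subcategories. In contrast with the double in \cite{AP}, it is not Morita equivalent to an abelian extension. See Theorem \ref{thm:modular}.
\end{enumerate}

The proof of existence is as follows. The algebras in the list are graded, and the weight $w$ of $\Omega$ is close to the highest weight of $\g$. We use Drinfeld's formulas modulo $\hbar^4$, where only $6$ has to be inverted. The obstruction in order $\hbar^k$ has weight $kw$. For $k\geq4$ this is too large for every class that does not involve a Frobenius twist of $\g$. The remaining classes do not vanish, but we show that the obstruction is invariant under the automorphisms of $(\g,\Omega)$ and occurs only for even $k$. This rules them out, apart from one class for $K(5)$ in characteristic $5$ that is treated directly.

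Let us mention the earlier work that is closest to ours. Lie algebras of Cartan type were quantized along triangular $r$-matrices, by means of twists, in \cite{Gr,HW}; see also \cite{Ge}. Non-degenerate braided categories in characteristic $p$ were obtained from doubles of finite group schemes in \cite{AG} and from commutative group schemes in \cite{YWZ}. The obstruction theory that we use comes from \cite{D,GS,MS}. The exclusion of the classical algebras adapts the determinant argument in Vafa's theorem, see \cite{E}.

\subsection*{Conventions}
A restricted simple Lie algebra is a finite-dimensional restricted Lie algebra that is simple as a Lie algebra. Gradings are by $\mathbb Z$ and the degree is called the \emph{weight}; a linear map has weight $\delta$ if it raises weights by $\delta$. The Frobenius twist of a graded space $V$ is denoted $V^{(1)}$; its weights are those of $V$ multiplied by $p$. We write $H^*(\g,-)$ for ordinary Lie algebra cohomology and $\Out\g=H^1(\g,\g)$. We set $\cO(z_1,\dots,z_m)=\ku[z_1,\dots,z_m]/(z_1^p,\dots,z_m^p)$.

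Our conventions on quasi-Hopf algebras are those of \cite{D}. The category of finite-dimensional modules over $D$ is denoted $\Rep D$. Tensor subcategories are full and closed under subquotients.

\section{Restricted simple Lie algebras with an invariant form}

\subsection{The four families}\label{subsec:families}
We fix the following realizations, see \cite{St,SF}.

\begin{itemize}[leftmargin=*]
\item $S(3)$ is the derived algebra of the Lie algebra of divergence-free derivations of $\cO(x,y,z)$. A derivation with coefficients of degree $i$ has weight $i-1$.

\smallbreak
\item Let $P=\cO(x_1,\dots,x_n,y_1,\dots,y_n)$ and
\begin{align*}
\{f,g\}&=\sum_i(\pa_{x_i}f\,\pa_{y_i}g-\pa_{y_i}f\,\pa_{x_i}g), & N_i&=x_iy_i, & \omega&=\prod_iN_i^{p-1}.
\end{align*}
Then $H(2n)=\{P,P\}/\ku$. The monomials other than $1$ and $\omega$ form a basis, and $f$ has weight $\deg f-2$.

\smallbreak
\item For $n\equiv-3\bmod p$, $K(2n+1)$ is $P[t]/(t^p)$ with the bracket
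\[
[f,g]=(2f-Ef)\,\pa_tg-(2g-Eg)\,\pa_tf+\{f,g\},
\]
where $E=\sum_i(x_i\pa_{x_i}+y_i\pa_{y_i})$. Here $\deg t=2$ and $f$ has weight $\deg f-2$.

\smallbreak
\item For $p=5$, $M=\cO\oplus W\oplus\widetilde W$, where $\cO=\cO(x_1,x_2)$, $W$ is the subalgebra $\operatorname{Der}\cO$ and $\widetilde W$ is a copy of the space $W$. We only need the brackets
\begin{align*}
[X,f]&=X(f)-2\dv(X)f, & [X,\widetilde Y]&=\widetilde{[X,Y]}+2\dv(X)\widetilde Y,
\end{align*}
for $X,Y\in W$ and $f\in\cO$. If $f$ and the coefficients of $X$ have degree $i$, then $X$, $f$, $\widetilde X$ have weights $3i-3$, $3i-2$, $3i-1$.
\end{itemize}

The restricted simple Lie algebras were classified in \cite{BW,PS}. Their invariant forms were determined by Dzhumadil'daev and Farnsteiner for the Cartan types, see \cite[\S4.6]{SF}, and in \cite{PS} for $M$; see also the survey \cite{BKLS}. We use the outcome in the following form.

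\begin{theorem}\label{thm:known}
A non-classical restricted simple Lie algebra has a non-degenerate invariant bilinear form if and only if it belongs to one of the four families above. \qed
\end{theorem}

\emph{Except in \S\ref{subsec:exhaustion}, $\g$ is one of these algebras.} Write $\g=\bigoplus_{i=-r}^s\g_i$ with $\g_{-r}\neq0\neq\g_s$. By Schur's lemma $(\g\ot\g)^\g$ is a line, spanned by a non-degenerate symmetric tensor $\Omega$. Hence $\Omega$ is homogeneous, of weight
\[
w=s-r.
\]
The next table collects the numerical data. For the last column see \cite[\S7.1]{St}.
\begin{align}\label{eq:table}
\begin{tabular}{c|c|c|c|c}
$\g$ & $\dim\g$ & $r$ & $w$ & weights of $\Out\g$\\ \hline
$S(3)$ & $2(p^3-1)$ & $1$ & $3p-6$ & $0,\ 2p-3$\\
$H(2n)$ & $p^{2n}-2$ & $1$ & $2n(p-1)-4$ & $0,\ p-2,\ w+2$\\
$K(2n+1)$ & $p^{2n+1}$ & $2$ & $(2n+2)(p-1)-4$ & none\\
$M$ & $125$ & $3$ & $20$ & none
\end{tabular}
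\end{align}
For $H(2n)$, a basis of $\Out\g$ consists of the grading derivation, the derivations $x_i^{p-1}\pa_{y_i}$ and $y_i^{p-1}\pa_{x_i}$, and $\{\omega,-\}$. Notice that
\begin{align}\label{eq:w4r}
w\geq4r,\quad\text{with equality only for $H(2)$ and $p=5$.}
\end{align}

\subsection{Invariant endomorphisms}
Let $\Gamma$ be the group of automorphisms of $\g$ that preserve $\Omega$ and all the subspaces $\g_{\geq i}$. They preserve the $p$-operation, because $\g$ has no center. The group $\Gamma$ has the following two subgroups.

\begin{itemize}[leftmargin=*]
\item The group $L$ of linear substitutions, equal to $SL_3$, $Sp_{2n}$, $Sp_{2n}$, $SL_2$ in the four cases. It fixes $\Omega$ because it is perfect. It preserves the grading, and $\g_{-r}$ is a simple $L$-module. Let $T\subset L$ be the diagonal torus.

\smallbreak
\item The group $U$ of all automorphisms $\sigma$ with $(\sigma-\id)(\g_i)\subset\g_{>i}$ for every $i$. It fixes $\Omega$ because it is unipotent.
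\end{itemize}

The group $U$ is large: if $a\in\g_i$ and $i>0$, then there is $\sigma\in U$ with
\begin{align}\label{eq:exp}
\sigma=\id+\ad a+(\text{terms of weight}>i).
\end{align}
For the Cartan types this is proved in \cite{W}. For $M$, the space $H^2(M,M)$ has only negative weights \cite{V}, so $\id+\ad a$ can be corrected to an automorphism weight by weight.

\begin{lemma}\label{lemma:generation}
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item A homogeneous vector of $\g$ fixed by $U$ belongs to $\g_s$.
\item Let $0\neq\varphi\in\End\g$ be $\Gamma$-invariant of weight $\delta$. Then $\varphi$ commutes with $\ad\g_{>0}$ and with $\operatorname{Lie}L$, it is injective on $\g_{-r}$, and $\delta\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By simplicity and the PBW theorem, $\g_{-r}$ generates $\g$ as a $\g_{>0}$-module. Hence $[\g_{>0},\g]=\g_{>-r}$. Taking orthogonals, the centralizer of $\g_{>0}$ is $\g_s$. By \eqref{eq:exp}, a homogeneous element of $\g$ or of $\End\g$ fixed by $U$ is annihilated by $\g_{>0}$. This gives (i). It also shows that $\varphi$ is determined by its restriction to the simple $L$-module $\g_{-r}$, and (ii) follows.
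\end{proof}

\begin{lemma}\label{lemma:endomorphisms}
Let $0\neq\varphi\in\End\g$ be $\Gamma$-invariant of weight $\delta\neq0$. If $w$ divides $p\delta$, then $\g=K(5)$, $p=5$ and $\delta=24=s+r$.
\end{lemma}

\begin{proof}
In each case we choose a $T$-eigenvector $v\in\g_{-r}$ and set $g=\varphi(v)$. By Lemma \ref{lemma:generation}, $g\neq0$ and $\delta>0$. Moreover $g$ has the same $T$-character as $v$, and it commutes with every element of $\operatorname{Lie}L+\g_{>0}$ that commutes with $v$.

\smallbreak
\emph{The case $S(3)$.} Take $v=\pa_z$. Then
\[
g=x^jy^jz^{j-1}(a\,x\pa_x+b\,y\pa_y+c\,z\pa_z),\qquad a,b,c\in\ku,
\]
where $\delta=3j$. Since $3j-1\leq s$, we have $1\leq j\leq p-2$. The coefficients of $\pa_z$ in the brackets of $x\pa_y$, $x\pa_z$, $y\pa_z$ with $g$ give $cj=cj-a=cj-b=0$. Thus $g=0$, a contradiction.

\smallbreak
\emph{The case $H(2n)$.} Take $v=x_1$, so that $g\in x_1\ku[N_1,\dots,N_n]$. From $\{x_1^2,g\}=0$ we get $g=x_1h_0+x_1N_1^{p-2}h_1$ with $h_0,h_1\in\ku[N_2,\dots,N_n]$. For $i>1$ we have
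\[
0=\{x_1x_i,g\}=x_1^2\,\pa_{y_i}h_0-2x_1^{p-1}y_1^{p-3}x_ih_1 .
\]
Hence $h_0$ is a constant and $h_1$ is a multiple of $\prod_{i>1}N_i^{p-1}$. As $\delta>0$, it follows that $\delta=w+2$. Then $w$ divides $2p$, which is impossible because $4$ divides $w$.

\smallbreak
\emph{The case $K(2n+1)$.} Take $v=1$. The coefficients of $g$, as a polynomial in $t$, are polynomials in the $N_i$ that Poisson commute with all $x_ix_j$. The brackets with $x_i^2$ show that in each monomial the exponent of $N_i$ is $0$ or $p-1$. The brackets with $x_ix_j$ show that these exponents are equal. Since $g$ is homogeneous and $n\geq2$, it is a multiple of $t^j$ or of $t^j\omega$. Now $[x_1^3,t^j]=-jt^{j-1}x_1^3$ and $\delta>0$, so we may assume that $g=t^j\omega$.

The operator $(\ad tx_1)^2+\ad(tx_1^2)$ annihilates $1$, hence also $g$. But it maps $t^j\omega$ to $t^{j+2}\pa_{y_1}^2\omega$. Therefore $j\geq p-2$, that is $\delta\in\{w+2,w+4\}$. So $w$ divides $2p$ or $4p$. Since $n\geq p-3$, we have $w\geq2p(p-3)$. This leaves only $p=5$, $n=2$, $w=20$, $\delta=24$.

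\smallbreak
\emph{The case $M$.} Here $4$ divides $\delta$. Take $v=\pa_2$, which commutes with $x_1\pa_2$, $x_1^2\pa_1$ and $\widetilde{x_1\pa_1}$. Put
\[
X_j=a\,x_1^{j+1}x_2^{j-1}\pa_1+b\,x_1^jx_2^j\pa_2,\qquad a,b\in\ku.
\]
For $\delta=4,8,12,16,20,24$ the element $g$ has the form, respectively,
\[
ax_1,\qquad\widetilde X_1,\qquad X_2,\qquad ax_1^3x_2^2,\qquad\widetilde X_3,\qquad X_4 .
\]
The first, the fourth and the last are excluded by
\begin{align*}
[x_1^2\pa_1,x_1]&=-3x_1^2, & [x_1\pa_2,x_1^3x_2^2]&=2x_1^4x_2, & [X_4,\widetilde{x_1\pa_1}]&=-4\widetilde X_4 .
\end{align*}
For the others we use
\begin{align*}
[x_1\pa_2,X_j]&=a(j-1)\,x_1^{j+2}x_2^{j-2}\pa_1+(bj-a)\,x_1^{j+1}x_2^{j-1}\pa_2,\\
[x_1^2\pa_1,\widetilde X_j]&=a(j+3)\,x_1^{j+2}x_2^{j-1}\widetilde\pa_1+b(j+4)\,x_1^{j+1}x_2^{j}\widetilde\pa_2 .
\end{align*}
The first formula holds also in $\widetilde W$. It gives $a=bj$ for $j=1,2,3$, and $a=0$ for $j=2$. The second gives $a=0$ for $j=1$, and $b=0$ for $j=3$. Thus $g=0$, a contradiction.
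\end{proof}

\section{The deformation complexes}

Let $A=\ug(\g)$, with multiplication $m_0$, comultiplication $\Delta_0$ and augmentation ideal $A^+$. Since $\g_i^{[p]}\subset\g_{pi}$, it is a finite-dimensional graded Hopf algebra. The group $\Gamma$ acts on $A$.

\subsection{Obstructions}
We recall the bicomplex of \cite{GS}, in the version for quasi-bialgebras \cite{MS}. Let
\[
C^{i,j}=\Hom\big((A/\ku1)^{\ot i},(A^+)^{\ot j}\big),\qquad i\geq0,\quad j\geq1.
\]
The differential $d_h$ that raises $i$ is the Hochschild differential, where $A$ acts on $A^{\ot j}$ through the iterated coproduct $\Delta^{(j)}$. The differential $d_v$ that raises $j$ is the dual one. Let $(C,d)$ be the total complex.

Given $F\in C^{i,j}$, put
\[
f(a_1,\dots,a_i)=F(a_{1(1)},\dots,a_{i(1)})\,\Delta^{(j)}(a_{1(2)}\cdots a_{i(2)}).
\]
The map $F\mapsto f$ is bijective. In terms of $F$, $d_h$ becomes the differential that computes $H^*(A,(A^+)^{\ot j})$ for the adjoint action. Since $A$ is cocommutative, $d_v$ becomes the cobar differential of the coalgebra $A$, applied to the values of $F$. We use this description in \S\ref{subsec:high}.

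A \emph{datum} is a triple $\cA=(m,\Delta,\Phi)$ that belongs to
\[
(m_0,\Delta_0,1)+\hbar\,C^3[[\hbar]],\qquad C^3=C^{2,1}\oplus C^{1,2}\oplus C^{0,3}.
\]
The unit and counit axioms hold automatically. We say that $\cA$ has \emph{order $k$} if the other axioms of a quasi-bialgebra hold modulo $\hbar^k$:
\begin{gather*}
(ab)c=a(bc),\qquad\Delta(ab)=\Delta(a)\Delta(b),\\
(\id\ot\Delta)\Delta(a)\cdot\Phi=\Phi\cdot(\Delta\ot\id)\Delta(a),\qquad
\Phi_{1,2,34}\Phi_{12,3,4}=\Phi_{2,3,4}\Phi_{1,23,4}\Phi_{1,2,3}.
\end{gather*}
In this case the coefficients of $\hbar^k$ in the four defects, taken with suitable signs, form an element
\[
o_k(\cA)=(\alpha,\beta,\gamma,\pi)\in C^{3,1}\oplus C^{2,2}\oplus C^{1,3}\oplus C^{0,4}=C^4.
\]
The next two lemmas are standard. We include the arguments, which do not depend on the characteristic.

\begin{lemma}\label{lemma:obstruction}
Let $\cA$ be a datum of order $k$, considered modulo $\hbar^{k+1}$.
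\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item If $c\in C^3$, then $o_k(\cA+\hbar^kc)=o_k(\cA)+dc$.
\item Let $b=(b',b'')\in C^{1,1}\oplus C^{0,2}$ and $1\leq j\leq k$. Transport $\cA$ along $\id\pm\hbar^jb'$ and twist it by $1\pm\hbar^jb''$. The result is a datum of order $k$ with the same $o_k$, congruent to $\cA+\hbar^jdb$ modulo $\hbar^{j+1}$.
\item $o_k(\cA)$ is a cocycle.
\end{enumerate}
\end{lemma}

\begin{proof}
Two rules hold modulo $\hbar^{k+1}$. First, a defect is divisible by $\hbar^k$, so whatever is applied to it or substituted into it may be replaced by its value at $\hbar=0$. Second, a defect vanishes when one of its arguments is $1$. So an axiom holds exactly when it is applied to a tensor congruent to $1$ modulo $\hbar$, such as $\Phi$ or a twist.

Linearizing the axioms gives (i). By the second rule the usual computation for a twist remains valid, and by the first it does not change the defects. This gives (ii).

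For (iii), passing through the five bracketings of a product of four elements gives $d_h\alpha=0$. Expanding $\Delta((ab)c)$ and $\Delta(a(bc))$ gives $d_v\alpha=\pm d_h\beta$. Expanding $\gamma(ab)$ gives $d_v\beta=\pm d_h\gamma$. Next place the five iterated coproducts of $a$ in $A^{\ot4}$ at the vertices of the pentagon. Each edge intertwines its ends up to one of the five terms of $\hbar^kd_v\gamma(a)$. Comparing the two paths we get $d_v\gamma=\pm d_h\pi$. Finally consider the associahedron on five letters. Its three squares commute by the second rule, and its six pentagons commute up to the six terms of $\hbar^kd_v\pi$. Hence $d_v\pi=0$. The signs are those of $d$, because by (i) the same identities hold for every $dc$.
\end{proof}

For the $R$-matrix we use the total complex $B$ of
\[
B^{i,j,l}=\Hom\big((A/\ku1)^{\ot i},(A^+)^{\ot j}\ot(A^+)^{\ot l}\big),\qquad i\geq0,\quad j,l\geq1.
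\]
Its differentials are $d_h$ and, in terms of $F$, the cobar differentials of the two groups of factors.

\begin{lemma}\label{lemma:obstruction-R}
Let $\cA$ be a datum that is a quasi-bialgebra. Assume that $R\in1+\hbar B^{0,1,1}[[\hbar]]$ satisfies $R\Delta(a)=\Delta^{\rm op}(a)R$ and the two hexagons modulo $\hbar^k$. Then the coefficients of $\hbar^k$ in the three defects form a cocycle in
\[
B^3=B^{1,1,1}\oplus B^{0,2,1}\oplus B^{0,1,2}.
\]
Adding $\hbar^kc$ to $R$, where $c\in B^2=B^{0,1,1}$, adds $dc$ to this cocycle.
\end{lemma}

\begin{proof}
The same two rules apply, and the last claim follows by linearization. The cocycle condition has six components. The one in $B^{2,1,1}$ comes from expanding $R\Delta(ab)$. Those in $B^{1,2,1}$ and $B^{1,1,2}$ come from moving an iterated coproduct of $a$ across the two sides of a hexagon. For the last three, expand by the hexagons, in the two possible orders, the braidings
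\[
c_{X_1\ot X_2\ot X_3,\,Y},\qquad c_{X_1\ot X_2,\,Y_1\ot Y_2},\qquad c_{X,\,Y_1\ot Y_2\ot Y_3}.
\]
The fully expanded expressions agree by the pentagon and by naturality with respect to $\Phi$ and $R$, which holds by the second rule. So the defects collected on the way add up to zero.
\end{proof}

\subsection{Cohomology in high weights}\label{subsec:high}
The complexes $C$ and $B$ are graded by weight. The group $\Gamma$ acts on them and does not lower weights. We indicate by the subscript $\geq4w$ the sum of the components of weight at least $4w$.

\begin{prop}\label{prop:cohomology}
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item $H^3(C)_{\geq4w}=0$, $H^3(B)_{\geq4w}=0$ and $H^2(B)=\ku\Omega$.
\item $H^4(C)_{\geq4w}$ has a finite filtration by graded $\Gamma$-submodules such that each factor embeds, as a graded $\Gamma$-module, in one of
\begin{align}\label{eq:four-spaces}
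&(\g^*\ot\g)^{(1)}, & &(S^2\g)^{(1)}, & &\g^{(1)}\ot\Out\g, & &\g^{(1)}\ot H^2(\g,\ku).
\end{align}
\end{enumerate}
\end{prop}

\begin{proof}
We combine three natural spectral sequences. The cohomology of the cobar complex of $A$ is $Q^*=\Ext^*_{A^*}(\ku,\ku)$. Filtering $C$ by $i$ we get
\begin{align}\label{eq:ss}
H^i(A,Q^j)\Longrightarrow H^{i+j}(C),\qquad j\geq1.
\end{align}
By the PBW theorem $A^*$ is a truncated polynomial algebra with cotangent space $\g^*$. Its adic filtration induces a filtration on $Q^j$ with factors
\[
\Lambda^l\g\ot(S^c\g)^{(1)},\qquad l+2c=j,
\]
see \cite[I.4.27]{J}. Here $\g$ acts trivially on the Frobenius twist. Finally, for a restricted module $V$ there is the spectral sequence of \cite{FP}, see also \cite[I.9]{J}:
\[
(S^a\g^*)^{(1)}\ot H^b(\g,V)\Longrightarrow H^{2a+b}(A,V).
\]
Therefore $H^q(C)$ has a filtration whose factors are subquotients of
\begin{align}\label{eq:E-terms}
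(S^a\g^*\ot S^c\g)^{(1)}\ot H^b(\g,\Lambda^l\g),\qquad 2a+2c+b+l=q,\quad(c,l)\neq(0,0).
\end{align}
The weights of $H^b(\g,\Lambda^l\g)$ are at most $br+ls=lw+(b+l)r$.

\smallbreak
Let $q=3$. The terms with $a+c=1$ vanish, because $\g^\g=0=H^1(\g,\ku)$. The others have weights at most $3w+3r<4w$, by \eqref{eq:w4r}. Hence $H^3(C)_{\geq4w}=0$. It also follows that in weights $\geq4w$ no differential arrives in total degree $4$, in any of the three spectral sequences. So for $q=4$ the factors are \emph{submodules} of the spaces \eqref{eq:E-terms}.

\smallbreak
Let $q=4$ and $a=c=0$. If $l\leq3$, then the weights are at most $3w+4r\leq4w$. Equality would require $\g=H(2)$ and a non-zero cochain $\g_{-r}\to\Lambda^3\g_s$, but then $\dim\g_s=2$. If $l=4$, consider an invariant of weight $\geq4w$ in $\g^{\ot4}$. Its contractions with $(\g^*)^{\ot3}$ span an ideal of $\g$, whose weights are at least $4w-3s>0$. This ideal is zero, and so is the invariant.

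Let $q=4$ and $a+c>0$. We have $(\Lambda^2\g)^\g=0$. By \eqref{eq:table}, the weights of $\g^{*(1)}\ot\Out\g$ are at most $p+w+2<4w$. The terms that remain are those in \eqref{eq:four-spaces}. This proves (ii).

\smallbreak
In the same way $H^2(B)=(\g\ot\g)^\g$, and $H^3(B)$ is built from subquotients of
\[
H^1(\g,\g\ot\g),\qquad(\g\ot\Lambda^2\g)^\g,\qquad\g^\g\ot\g^{(1)}=0.
\]
Their weights are at most $3s<4w$.
\end{proof}

\begin{prop}\label{prop:invariants}
Let $k\geq4$ be even and let $o\in C^4$ be a cocycle of weight $kw$ whose class is $\Gamma$-invariant. If $k=6$, assume also that the component of $o$ in $C^{2,2}$ is zero. Then $o$ is a coboundary.
\end{prop}

\begin{proof}
Suppose that the class of $o$ is not zero. By Proposition \ref{prop:cohomology}, its leading term is a non-zero $\Gamma$-invariant vector $v$ of weight $kw$ in one of the spaces \eqref{eq:four-spaces}.

\smallbreak
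\emph{Step 1: the last two spaces.} There is a $\Gamma$-equivariant injection
\[
H^2(\g,\ku)\hookrightarrow H^1(\g,\g^*)\simeq\Out\g
\]
of weight $w$. So we may assume that $v\in\g^{(1)}\ot\Out\g$ is homogeneous, of weight divisible by $w$. Write $v=\sum_ev_e$ with $v_e\in\g^{(1)}\ot(\Out\g)_e$, and let $e$ be minimal with $v_e\neq0$. The group $U$ acts trivially on the factors of the weight filtration of $\Out\g$. Hence $v_e$ is fixed by the action of $U$ on the first tensor factor. By Lemma \ref{lemma:generation} (i), $v_e\in\g_s^{(1)}\ot(\Out\g)_e$. Thus $w$ divides $ps+e$, or equivalently $pr+e$.

We now use \eqref{eq:table}. For $S(3)$, the number $3(p-2)$ divides neither $p$ nor $3(p-1)$. For $H(2n)$, $w$ is even, so $e=p-2$ and $w$ divides $2p-2$. This forces $n=1$ and $p=5$.

In this last case the weights $0,3,6$ of $\Out\g$ are distinct modulo $5$, hence $v=v_3$. Since $U$ fixes $\g_s$, it fixes a non-zero vector of $(\Out\g)_3$. This space is spanned by $y_1^4\pa_{x_1}$ and $x_1^4\pa_{y_1}$. These derivations are the leading terms of the substitutions $x_1\mapsto x_1+y_1^4$ and $y_1\mapsto y_1+x_1^4$, which belong to $U$. So the fixed vector commutes with both in $\Out\g$. This is impossible, because their bracket is $\pm\{\omega,-\}$, which is not inner.

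\smallbreak
\emph{Step 2: the first two spaces.} Identify $\g\ot\g$ with $\End\g$ by means of $\Omega$. Then $v$ is the Frobenius twist of a $\Gamma$-invariant endomorphism, of weight $\delta$ say. We have $kw=p\delta$ in the first space and $kw=p(w+\delta)$ in the second. If $\delta=0$, then $k=0$ or $k=p$, contrary to the hypothesis. By Lemma \ref{lemma:endomorphisms} we get $\g=K(5)$, $p=5$, $w=20$ and $\delta=24$. The second space would give $k=11$. Hence $k=6$, and $v$ is a non-zero multiple of
\[
(u^*\ot t^4\omega)^{(1)},
\]
where $u\in\g_{-2}$ denotes the constant polynomial $1$ and $u^*$ is the homogeneous functional with $u^*(u)=1$. This term belongs to the factor $i=j=2$ of \eqref{eq:ss}.

\smallbreak
\emph{Step 3: the remaining class.} Let $\lambda\in\g^*$ be the coefficient of the monomial $t^4\pa_{y_1}\omega$. Define $f\in A^*$ by $f(a)=\lambda(a\cdot x_1)$, for the adjoint action of $A$ on $\g$. Since $\ad u=2\pa_t$, we have
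\[
f(ua)=f(au)=0\quad(a\in A),\qquad f(1_A)=0,\qquad f(t^4\omega)\neq0.
\]
Let $A'=\ku[u]/(u^5)\subset A$ and let $A''$ be the coalgebra dual to $\ku[\xi]/(\xi^5)$. The algebra map $\xi\mapsto f$ is dual to a coalgebra map $A\to A''$ that is invariant under the adjoint action of $A'$. Restricting the arguments of a cochain to $A'$ and projecting its values to $A''$, we obtain a map of bicomplexes
\[
C^{i,j}\longrightarrow\Hom\big((A'/\ku1)^{\ot i},\ku\big)\ot(A''^+)^{\ot j}.
\]
The target is a tensor product of two complexes. Consider the K\"unneth component of the image of $o$ in the line
\[
H^2(A',\ku)\ot\Ext^2_{\ku[\xi]/(\xi^5)}(\ku,\ku).
\]
It is zero, because $o$ has no component in $C^{2,2}$. On the other hand, by the naturality of the spectral sequences it is the image of $v$. This image is a non-zero multiple of $\big(u^*(u)f(t^4\omega)\big)^5\neq0$, a contradiction.
\end{proof}

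\section{Quantizations}

\subsection{Existence}
We start from Drinfeld's formulas modulo $\hbar^4$:
\begin{align}\label{eq:start}
m&\equiv m_0, & \Delta&\equiv\Delta_0, & \Phi&\equiv1+\frac{\hbar^2}{24}[\Omega_{12},\Omega_{23}], & R&\equiv\sum_{i=0}^3\frac{(\hbar\Omega/2)^i}{i!}.
\end{align}

\begin{lemma}\label{lemma:start}
The formulas \eqref{eq:start} define a quasitriangular quasi-bialgebra modulo $\hbar^4$.
\end{lemma}

\begin{proof}
The tensor $[\Omega_{12},\Omega_{23}]=[\Omega_{23},\Omega_{13}]=[\Omega_{13},\Omega_{12}]$ is an alternating invariant in $\g^{\ot3}$. Hence $\Phi$ and $R$ commute with the coproducts, and the pentagon holds modulo $\hbar^4$. By the Campbell--Hausdorff formula, in the free algebra $\mathbb Z[\frac16]\langle X,Y\rangle$ we have, modulo terms of degree $4$,
\[
e^{X+Y}\equiv e^Ze^Xe^Ze^Ye^Z,\qquad Z=-\tfrac16[X,Y].
\]
The two hexagons are this identity for $X=\hbar\Omega_{13}/2$, with $Y=\hbar\Omega_{23}/2$ and $Y=\hbar\Omega_{12}/2$.
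\end{proof}

A power series in $\hbar$ with coefficients in a graded space is \emph{homogeneous} if its $j$-th coefficient has weight $jw$ for all $j$. It is \emph{admissible} if that coefficient involves only weights $\geq jw$.

\begin{theorem}\label{thm:existence}
Every Lie algebra in \S\ref{subsec:families} has a homogeneous quantization that satisfies \eqref{eq:start}. It is unique up to isomorphism and twisting.
\end{theorem}

\begin{proof}
We first construct the quasi-bialgebra. We prove by induction on $k\geq4$ that there is a homogeneous datum $\cA$ of order $k$ that satisfies \eqref{eq:start} and is an even polynomial in $\hbar$ of degree $<k$. The case $k=4$ is Lemma \ref{lemma:start}. Let $\cA$ be given for some $k$. By Lemma \ref{lemma:obstruction}, $o=o_k(\cA)$ is a cocycle, and it has weight $kw$. If $k$ is odd, then $o=0$ and $\cA$ has order $k+1$. Assume that $k$ is even.

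We claim that the class of $o$ is $\Gamma$-invariant. Let $\sigma\in\Gamma$. Then $\cA'=\sigma\cA$ is an admissible datum of order $k$ with $o_k(\cA')=\sigma o$. Since $\sigma$ fixes $\Omega$, we have $\cA'\equiv\cA$ modulo $\hbar^4$. Suppose that
\[
\cA'\equiv\cA+\hbar^jc\mod\hbar^{j+1},\qquad4\leq j<k.
\]
Then $c\in C^3_{\geq jw}$, and $c$ is a cocycle by Lemma \ref{lemma:obstruction} (i). By Proposition \ref{prop:cohomology} (i), $c=db$ with $b\in C^2_{\geq jw}$. We apply Lemma \ref{lemma:obstruction} (ii) to $\cA'$ and $-b$. The new datum is admissible, has the same $o_k$, and is congruent to $\cA$ modulo $\hbar^{j+1}$. After finitely many steps $\cA'\equiv\cA$ modulo $\hbar^k$. Then $\sigma o-o$ is a coboundary, and the claim follows.

If $k=6$, then $m$ and $\Delta$ involve only $\hbar^0$ and $\hbar^4$. So $\Delta(ab)-\Delta(a)\Delta(b)$ has no term in $\hbar^6$, that is, $o$ has no component in $C^{2,2}$. Thus Proposition \ref{prop:invariants} applies for every even $k$. We get $o=dc$ with $c$ of weight $kw$, and $\cA-\hbar^kc$ has order $k+1$. This completes the induction.

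In the limit we obtain a homogeneous quasi-bialgebra. It has an antipode, as does any flat formal deformation of a quasi-Hopf algebra \cite[Theorem 1.6]{D}. By Lemma \ref{lemma:obstruction-R}, the obstruction to extending a homogeneous $R$ in order $\hbar^k$, $k\geq4$, lies in $H^3(B)$ and has weight $kw$. It vanishes by Proposition \ref{prop:cohomology} (i). Finally $R_{21}R\equiv1+\hbar\Omega$ modulo $\hbar^2$, so we have a quantization.

Given two homogeneous solutions, the argument used for the claim identifies their quasi-bialgebras, by a homogeneous isomorphism and a homogeneous twist that are trivial modulo $\hbar^4$. The first difference between the $R$-matrices is then an element of $H^2(B)$ of weight $\geq4w$, hence it is zero.
\end{proof}

\subsection{Exhaustion}\label{subsec:exhaustion}
In a rigid braided category we write $c^2_{X,Y}=c_{Y,X}c_{X,Y}$. By comparing the Drinfeld isomorphisms $X\to X^{**}$ of the braiding and of its reverse, one obtains a natural automorphism $z$ of the identity functor with
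\begin{align}\label{eq:z}
z_{X\ot Y}&=(z_X\ot z_Y)\,(c^2_{X,Y})^2, & z_{X^*}&=z_X^*,
\end{align}
see \cite{E}.

\begin{lemma}\label{lemma:nilpotent}
Let $\g$ be any finite-dimensional restricted Lie algebra that has a quantization. Then there is $0\neq\Omega\in(\g\ot\g)^\g$ that is nilpotent in $\ug(\g)\ot\ug(\g)$.
\end{lemma}

\begin{proof}
Let $\cD$ be a quantization and write $R_{21}R=1+\hbar^k\Omega+\cdots$ with $\Omega\neq0$. Since $R_{21}R$ commutes with the coproduct, $\Omega$ is invariant. By the hexagons, $c^2_{X\ot X',Y}$ is the product of a conjugate of $c^2_{X,Y}\ot\id_{X'}$ and a conjugate of $\id_X\ot c^2_{X',Y}$. The same holds in the second variable. The coefficient of $\hbar^k$ in these identities shows that $\Omega$ is primitive in both factors. Thus $\Omega\in(\g\ot\g)^\g$.

Let $K$ be an algebraic closure of $\ku((\hbar))$ and let $\ell\colon K^\times\to\mathbb Q$ be any group homomorphism. For non-zero $X,Y\in\Rep(\cD\ot K)$ set
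\begin{align*}
b(X,Y)&=\frac{\ell(\det c^2_{X,Y})}{\dim X\dim Y}, & \tau(X)&=\frac{\ell(\det z_X)}{\dim X}.
\end{align*}
These numbers are weighted averages of their values on the composition factors. There are finitely many simple modules, so $b$ and $\tau$ are bounded. By the previous paragraph $b(X^{\ot N},Y)=N\,b(X,Y)$, hence $b=0$. Then \eqref{eq:z} gives $\tau(X^{\ot N})=N\tau(X)$, hence $\tau=0$.

As $\ell$ is arbitrary, $z$ acts on every simple module by a root of unity. The operators $z_{X\ot Y}$ and $z_X\ot z_Y$ commute. So by \eqref{eq:z} the eigenvalues of $R_{21}R$ on $\cD\ot\cD$ are roots of unity, and in particular they lie in $\ku$. But $R_{21}R\equiv1$ modulo $\hbar$, hence they are all $1$. Thus $R_{21}R-1$ is nilpotent, and so is its leading coefficient $\Omega$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{thm:classification}
A restricted simple Lie algebra over $\ku$ has a quantization if and only if it is isomorphic to $S(3)$, to $H(2n)$, to $K(2n+1)$ with $n\equiv-3\bmod p$, or, when $p=5$, to $M$.
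\end{theorem}

\begin{proof}
These algebras have quantizations by Theorem \ref{thm:existence}. Conversely, let $\g$ have a quantization and let $\Omega$ be as in Lemma \ref{lemma:nilpotent}. By simplicity, $\Omega$ is the Casimir tensor of a non-degenerate invariant form. In view of Theorem \ref{thm:known}, it remains to see that $\g$ is not classical.

Suppose that it is. Let $\theta$ be the highest root and $(e,h,f)$ the corresponding $\mathfrak{sl}_2$-triple. Then $\Omega(e\ot e)=(\theta,\theta)\,e\ot e$. The invariance of the form gives $2=\theta(h)=(e,f)(\theta,\theta)$. Hence $(\theta,\theta)\neq0$ and $\Omega$ is not nilpotent, a contradiction.
\end{proof}

\section{The finite quantum groups}

Let $\g$ be as in \S\ref{subsec:families}. Since $A$ has finitely many weights, the structure tensors $m$, $\Delta$, $\Phi$, $R$ of Theorem \ref{thm:existence} are polynomials in $\hbar$. We define $\ug_\Omega(\g)$ by setting $\hbar=1$. The subspaces $A_{\geq i}$ form a finite descending filtration, and
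\begin{align}\label{eq:gr}
\gr\ug_\Omega(\g)&=\ug(\g), & R_{21}R&=1+\Omega+(\text{terms of weight}>w).
\end{align}
The elements $\Phi$, $R$ and $R_{21}R$ differ from $1$ by terms of positive weight, so they are unipotent.

\begin{theorem}\label{thm:modular}
Let $\cC=\Rep\ug_\Omega(\g)$.
\begin{enumerate}[leftmargin=*,label=\rm{(\roman*)}]
\item $\ug_\Omega(\g)$ is a quasitriangular quasi-Hopf algebra of dimension $p^{\dim\g}$.
\item The only tensor subcategories of $\cC$ are $\Vect$ and $\cC$.
\item $\ug_\Omega(\g)$ is factorizable and ribbon, that is, $\cC$ is modular.
\item The Drinfeld center of $\cC$ has no symmetric tensor subcategory other than $\Vect$. In particular $\ug_\Omega(\g)$ is not Morita equivalent to an abelian extension of Hopf algebras.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Only the antipode is in question. Rescaling $A_i$ by $\hbar^{i/w}$ identifies $\ug_\Omega(\g)$ with the quantization over the field $\ku((\hbar^{1/w}))$. So an antipode exists over this field. Its existence amounts to the solvability of a finite system of polynomial equations with coefficients in $\ku$. By the Nullstellensatz there is a solution over $\ku$.

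\smallbreak
(ii) A tensor subcategory consists of the modules annihilated by a biideal $I$. By \eqref{eq:gr}, $\gr I$ is a biideal of $\ug(\g)$. The quotient is generated by primitive elements, so it equals $\ug(\g/\mathfrak i)$ for a restricted ideal $\mathfrak i$. Since $\g$ is simple, $I$ is zero or has codimension $1$.

\smallbreak
(iii) The M\"uger center of $\cC$ is a tensor subcategory. It is proper because $R_{21}R\neq1$, hence it is $\Vect$. By \cite{Sh}, $\cC$ is factorizable. Since $c^2$ is unipotent, the unipotent part $z_u$ of $z$ also satisfies \eqref{eq:z}. In odd characteristic a unipotent operator has a unique unipotent square root, which is one of its powers. Therefore $\vartheta=z_u^{1/2}$ satisfies $\vartheta_{X\ot Y}=(\vartheta_X\ot\vartheta_Y)c^2_{X,Y}$ and $\vartheta_{X^*}=\vartheta_X^*$.

\smallbreak
(iv) By (iii), the center is the category of modules over $\ug_\Omega(\g)\ot\ug_\Omega(\g)$, with the reverse braiding on the second factor. The leading term of its double braiding is $\Omega\oplus(-\Omega)\in(\g\oplus\g)^{\ot2}$. As in (ii), a tensor subcategory other than $\Vect$ determines a proper ideal $\mathfrak i$ of $\g\oplus\g$. The tensor $\Omega\oplus(-\Omega)$ is not zero modulo $\mathfrak i$, so the subcategory is not symmetric.

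Finally, an abelian extension is Morita equivalent to the category of coherent sheaves on a finite group scheme $G$, with associator given by a $3$-cocycle; see \cite{Sc} and \cite[\S3]{AN}. The center of this category contains the symmetric category $\Rep G$, and the order of $G$ is the dimension of the extension.
\end{proof}

\begin{remark}
The construction gives quasi-Hopf algebras. We have not determined which of them are twist equivalent to Hopf algebras, nor which of them lift to characteristic $0$. The simple Lie algebras that are not restricted, and the characteristics $2$ and $3$, are not treated here.
\end{remark}

\begin{thebibliography}{BKLS}

\bibitem[A+]{A+} N. Andruskiewitsch, D. Bagio, S. Della Flora, D. Flores, O. M\'arquez and H. M. Pe\~na Pollastri, \emph{On the Drinfeld doubles of Laistrygonian algebras in positive characteristic}, arXiv:2610.16665.

\bibitem[AN]{AN} N. Andruskiewitsch and S. Natale, \emph{On the finite generation of the cohomology of abelian extensions of Hopf algebras}, arXiv:2407.05881.

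\bibitem[AP]{AP} N. Andruskiewitsch and H. Pe\~na Pollastri, \emph{On the restricted Jordan plane in odd characteristic}, arXiv:2002.02514.

\bibitem[AG]{AG} D. Arreola and S. Gelaki, \emph{On the Drinfeld double of a finite group scheme and its representation category}, arXiv:2603.29639.

\bibitem[BW]{BW} R. E. Block and R. L. Wilson, \emph{Classification of the restricted simple Lie algebras}, J. Algebra \textbf{114} (1988).

\bibitem[BKLS]{BKLS} S. Bouarroudj, A. Krutov, D. Leites and I. Shchepochkina, \emph{Non-degenerate invariant (super)symmetric bilinear forms on simple Lie (super)algebras}, arXiv:1806.05505.

\bibitem[CLW]{CLW} C. Cibils, A. Lauve and S. Witherspoon, \emph{Hopf quivers and Nichols algebras in positive characteristic}, Proc. Amer. Math. Soc. \textbf{137} (2009).

\bibitem[D]{D} V. G. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. \textbf{1} (1990).

\bibitem[E]{E} P. Etingof, \emph{On Vafa's theorem for tensor categories}, Math. Res. Lett. \textbf{9} (2002).

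\bibitem[FP]{FP} E. M. Friedlander and B. J. Parshall, \emph{Cohomology of Lie algebras and algebraic groups}, Amer. J. Math. \textbf{108} (1986).

\bibitem[Ge]{Ge} S. Gelaki, \emph{Module categories over affine group schemes}, Quantum Topol. \textbf{6} (2015).

\bibitem[GS]{GS} M. Gerstenhaber and S. D. Schack, \emph{Bialgebra cohomology, deformations, and quantum groups}, Proc. Natl. Acad. Sci. USA \textbf{87} (1990).

\bibitem[Gr]{Gr} C. Grunspan, \emph{Quantizations of the Witt algebra and of simple Lie algebras in characteristic $p$}, J. Algebra \textbf{280} (2004).

\bibitem[HW]{HW} N. Hu and X. Wang, \emph{Quantizations of generalized Cartan type $S$ Lie algebras and of the special algebra $\mathbf S(n;\underline1)$ in the modular case}, arXiv:0902.2821.

\bibitem[J]{J} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[MS]{MS} M. Markl and S. Shnider, \emph{Drinfel'd algebra deformations, homotopy comodules and the associahedra}, Trans. Amer. Math. Soc. \textbf{348} (1996).

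\bibitem[PS]{PS} A. Premet and H. Strade, \emph{Simple Lie algebras of small characteristic VI. Completion of the classification}, J. Algebra \textbf{320} (2008).

\bibitem[Sc]{Sc} P. Schauenburg, \emph{Hopf bimodules, coquasibialgebras, and an exact sequence of Kac}, Adv. Math. \textbf{165} (2002).

\bibitem[Sh]{Sh} K. Shimizu, \emph{Non-degeneracy conditions for braided finite tensor categories}, Adv. Math. \textbf{355} (2019).

\bibitem[St]{St} H. Strade, \emph{Simple Lie algebras over fields of positive characteristic I. Structure theory}, de Gruyter, 2004.

\bibitem[SF]{SF} H. Strade and R. Farnsteiner, \emph{Modular Lie algebras and their representations}, Marcel Dekker, 1988.

\bibitem[V]{V} F. Viviani, \emph{Deformations of the restricted Melikian Lie algebra}, Comm. Algebra \textbf{37} (2009).

\bibitem[W]{W} R. L. Wilson, \emph{Automorphisms of graded Lie algebras of Cartan type}, Comm. Algebra \textbf{3} (1975).

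\bibitem[YWZ]{YWZ} H. Yadav, X. Wang and Q. Zhang, \emph{Quadratic elements and Witt classes of rank-one modular tensor categories}, arXiv:2612.04962.

\end{thebibliography}

\end{document}
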